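\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\HH{{\mathfrak H}}\def\sB{{\mathcal B}}\def\sL{{\mathcal L}}
\def\sP{{\mathcal P}}\def\sR{{\mathcal R}}
\def\ord{\operatorname{ord}}\def\tr{\operatorname{tr}}
\def\Im{\operatorname{Im}}\def\diag{\operatorname{diag}}
\def\eps{\epsilon}

\begin{document}
\title{The moduli space of abelian varieties\\ is not a Mori dream space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The perfect cone compactification $A_g^F$ of the moduli space of principally
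polarized abelian $g$-folds has Picard number two. Its divisor classes are
spanned by the Hodge class $M$ and the boundary $D$. A section of $kM-mD$ is a
Siegel modular form of weight $k$ and order at least $m$ at the cusp. For
$s\in\Q_{>0}$ let
$$R_g(s)=\bigoplus_m H^0\big(A_{g,\C}^F,\,m(sM-D)\big)$$
be the ring of forms of slope $s$. Shepherd-Barron \cite{SB} proved that $sM-D$
is ample exactly when $s>12$, so that $R_g(s)$ is finitely generated in that
range. He asked whether the total co-ordinate ring
$\bigoplus_{k,m}H^0(A_g^F,kM-mD)$ is of finite type, over $\Z$ or over another
base. Wang \cite{W} has shown that it is, over $\C$, when $g=6$. The main result
here is that in large genus it is not.

\begin{theorem}\label{main1}
There are arbitrarily small $s\in\Q_{>0}$ such that $R_g(s)$ is not finitely
generated for any $g\ge g_0(s)$.
\end{theorem}

\begin{corollary}\label{main2}
For all large $g$ the total co-ordinate ring of $A_g^F$ is not of finite type
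over $\Z$ or over any field of characteristic zero. No toroidal
compactification of $A_{g,\C}$, at any level, is a Mori dream space.
\end{corollary}

So the minimal model program, which finds the canonical model of $A_g$ at slope
$g+1$, cannot be run for every big divisor on $A_g^F$. The obstruction already
lives on a surface, a blow-up of the universal elliptic curve. The order of a
Jacobi form is defined in Section \ref{surface}.

\begin{theorem}\label{main3}
There are $s,\mu\in\Q_{>0}$ such that the Jacobi forms of degree one with weight
$sm$, index $\mu m$ and order at least $m$, for varying $m$, make up a ring that
is not finitely generated.
\end{theorem}

Mori dream spaces were introduced by Hu and Keel \cite{HK}. Keel \cite{K} and
Castravet and Tevelev \cite{CT} showed that many moduli spaces of pointed curves
are not of this kind. Their arguments use the many divisor classes on those
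spaces, whereas $A_g^F$ has two, and every nef class on it other than a multiple
of $12M-D$ is semi-ample. Botero, Burgos Gil, Holmes and de Jong \cite{BBHJ}
showed that rings of Siegel--Jacobi forms with no condition on the order are not
finitely generated. That comes from a toroidal b-divisor that is not Cartier, a
phenomenon which a positive order removes. The only input from the birational
geometry of $A_g$ that we need is that the least slope $s_g$ of a cusp form
satisfies
\begin{equation}\label{slope}
1/(Cg)\le s_g\le C/g .
\end{equation}
The upper bound comes from Tai's method \cite{T}, \cite[Th.~5.19]{G}. The lower
bound is due to Bakker and Grushevsky \cite[Th.~1.2]{BG}.

The difficulty is to pass from Jacobi forms to Siegel forms. Forms of small slope
are known only through a dimension count, which does not control them along a
subvariety, and an approximate extension theorem cannot detect a failure of
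finite generation. Here is an outline.

\noindent(1) Theta blocks \cite{GSZ} determine a Zariski decomposition on the
surface accurately enough to show that its positive part is not semi-ample, as
in Zariski's example \cite{Z}.

\noindent(2) The surface corresponds to a sublattice $\Lambda_0\subset\Z^{2g}$ of
rank $3$. We construct a plurisubharmonic (psh) function of very small weight
that vanishes at every cusp outside $\Lambda_0$ and is only slightly singular
along the surface. Averaging Hecke translates of a form of small slope gains a
factor $1+1/2p$ at each cusp that is not congruent to $\Lambda_0$ modulo $p$, and
the product of these factors diverges.

\noindent(3) The cusps that are congruent to $\Lambda_0$ modulo a large prime are
sparse. They are handled, uniformly in $g$, by a form of Lerman's symplectic cut
\cite{L}, applied to a function modelled on the height functions of \cite{EMM}.

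\noindent(4) The small error left by (2) and (3) is removed exactly, by patching
along a thin tube. This uses Kiselman's minimum principle and attenuation of
singularities \cite{Ki1,Ki2}, Demailly's gluing \cite{D} and Berndtsson's
positivity theorem \cite{Be,PT}.

\section{A surface}\label{surface}

Write points of $\HH_2$ as
$Z=\left(\begin{smallmatrix}\sigma&z\\ z&\tau\end{smallmatrix}\right)$. Let
$e_1,e_2,f_1,f_2$ be the standard symplectic basis and put $b=e_1$. Let
$G_1\subset Sp_4(\R)$ be the stabilizer of $b$ and $\Gamma_1$ its group of integer
points. For a Jacobi form $\phi=\sum\alpha(l,r)q^l\zeta^r$ of weight $k$ and index
$n$ put, following \cite{GSZ},
$$\ord(\phi,x)=\min\{l+rx+nx^2:\alpha(l,r)\ne0\}.$$
For a primitive vector $v=ce_2+de_1$ with $c\ge1$ put
$\ord_v\phi=c^2\ord(\phi,d/c)$. This is the minimum of $T[v]$ over the exponents
$T$ of $\phi e^{2\pi in\sigma}$. Say that $\phi$ has \emph{order} at least $m$ if
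$\ord_v\phi\ge m$ for all $v$.

Fix a large integer $a$ such that $p=2a+1$ is prime. Call $v$ \emph{marked} if
$c\le6a$; the fractions $d/c$ then form a Farey sequence. For consecutive marked
vectors $v,v'$ write $Z=\zeta_bb^2+\zeta_vv^2+\zeta_{v'}v'^2$, where $v^2=vv^t$,
and put $q_*=\exp(2\pi i\zeta_*)$. These are orbifold co-ordinates on a partial
toroidal compactification of $\Gamma_1\backslash\HH_2$. The divisor $q_b=0$ is a
projective orbifold surface $S$, a model of the universal elliptic curve modulo
$\pm1$. Its singular fibre is the union of the curves $C_v=\{q_b=q_v=0\}$. Let
$\Theta$ be the conormal bundle of $S$. Then $\phi$ is a section of $kM+n\Theta$
that vanishes to order $\ord_v\phi$ along $C_v$.

Let $X_c\subset S$ be the closure of the locus of points of exact order $c$. For
$c\le6a$ these curves are disjoint and transverse to the singular fibre, and
$M+X_c$ is nef, since it has degree zero on $X_c$. The class $\Theta$ is positive
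on vertical curves. It is nef, because $\vartheta(\tau,jz)$ is a section of
$(M+j^2\Theta)/2$ for every $j$. So $M+\Theta$ is ample.

\begin{lemma}\label{orders}
Let $\phi\ne0$ have weight $k$, index $n$ and multiplicity $m_c$ along $X_c$.
Suppose that $\ord_v\phi\ge m>0$ for all marked $v$.

\noindent{\rm(i)} If $n\le6a^2m$, then $\phi$ has order at least $m$.

\noindent{\rm(ii)} For $c\le6a$, let $\bar o$ be the mean of $\ord(\phi,x)$ over
the points $x\tau+y$ of exact order $c$. Then $k+m_c\ge12\bar o\ge12m/c$. The
first inequality is an equality if $X_c$ meets no other component of the divisor
of $\phi$ except the $C_v$.

\noindent{\rm(iii)} Let $v$ be marked, with $\ord_v\phi=m+\varepsilon$. Let
$c',c''\le6a$ be the denominators of Farey neighbours of $d/c$, one on each side.
Then
$$c(m_c+m_{2c})\le\sum_{c^*\in\{c',c''\}}\frac{n+(m+\varepsilon)c^{*2}-mc^2}{cc^*}.$$
\end{lemma}

\begin{proof}
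(i) For consecutive marked $v,v'$ we have $\pm b=c'v-cv'$ and $c^2+c'^2>18a^2$.
So $T[b]=n$ and $T[v],T[v']\ge m$ force $T(v,v')>0$, and then $T\ge m$ on all
positive combinations of $v$ and $v'$.

(ii) Apply the valence formula to the leading Taylor coefficient of $\phi$ along
$X_c$, which is a modular form of weight $k+m_c$. The discriminant $\Delta_c$ of
the quotient curve by $x\tau+y$ has weight $12$ and $q$-order
$c/\operatorname{den}(x)^2$. So the mean of $\operatorname{den}(x)^{-2}$ is $1/c$.

(iii) Up to a monomial, the terms of $\phi$ of least order at $d/c$ form a
polynomial in $q^{-d}\zeta^c$. It vanishes to order at least $m_c$ at $1$ and at
least $m_{2c}$ at $-1$. So the values of $r$ in these terms span an interval of
length at least $c(m_c+m_{2c})$. The conditions at the two neighbours, which are
at distance $1/cc^*$, bound the ends of this interval and give the inequality.
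\end{proof}

Put $L(s,\mu)=sM+\mu\Theta-\sum C_v$. From now on
$$s=5/a+\eps_0,\qquad\mu=5a^2-20+\eps_0,\qquad L=L(s,\mu),$$
where $\eps_0>0$ is rational and very small.

\begin{lemma}\label{zariski}
$L$ is big. Its Zariski decomposition $L=P+N$ has these properties, where $n_v$ is
the coefficient of $C_v$ in $N$.

\noindent{\rm(i)} The components of $N$ are among the $C_v$ and the $X_c$ with
$c<3a$. They are exactly the curves on which $P$ has degree zero.

\noindent{\rm(ii)} If $c$ divides $2a$, $2a+1$ or $2a+2$, then
$n_v/c^2=O(a^{-4})$.

\noindent{\rm(iii)} $N$ contains $X_c$ for $c\le2a+2$. It contains $C_v$ if
$c>3a$, and also if $1/(a+1)\le d/c\le1/a$.
\end{lemma}

\begin{proof}
Adding a small multiple of the ample class $M+\Theta$ to a big class decreases the
negative part, preserves its support, and makes the positive part positive on all
other curves. So the second sentence of (i) holds, and for the rest we can take
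$\eps_0=0$.

Let $\nu$ be a finitely supported probability measure on $\Z$. Put
$s_\nu=12\sum\nu_j^2$ and $r_d=24\sum_j\nu_j\nu_{j+d}$. Consider the theta block,
with real exponents,
$$\Delta^{s_\nu/12}\prod_{d\ge1}\big(\vartheta(\tau,dz)/\Delta^{1/24}\big)^{r_d}.$$
It has weight $s_\nu$ and index $12\operatorname{Var}\nu$. The factor
$\vartheta/\Delta^{1/24}$ has order $\frac12B_2(x)$, where $B_2$ is the periodic
Bernoulli function, so the block has order
\begin{equation}\label{fejer}
6\sum_{i,j}\nu_i\nu_jB_2((i-j)x)=\frac6{\pi^2}\sum_{j\ge1}\frac{|\hat\nu(jx)|^2}{j^2}
\ \ge\ \operatorname{den}(x)^{-2}.
\end{equation}
If its weight is less than $s$ and its index less than $\mu$, then $L$ is the sum
of an ample class and the effective divisor cut out by the block. So $L$ is big
and $N$ is at most that divisor.

For $i=0,1,2$ let $\nu^0$ be the convolution of the uniform measures on $h=2a+i$
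and on $h'=a-2i$ consecutive integers. Its weight and index are
$$\frac{12}h-\frac{4(h'^2-1)}{h^2h'}=\frac5a+O(a^{-3}),\qquad h^2+h'^2-2=5a^2+O(1).$$
If $j_0$ is its mean, then $a\nu^0_j$ approximates $\Pi((j-j_0)/a)$ for a
trapezoid $\Pi$ on $[-3/2,3/2]$. Choose a smooth even $f$, compactly supported in
$(-3/2,3/2)$, with $\int f=0$ and $\int x^2f=\int\Pi f=-1$. Add
$Ka^{-3}f((j-j_0)/a)$ to $\nu^0$ and rescale to mass $1$. This lowers the weight by
$(24+o(1))Ka^{-3}$ and the index by $(12+o(1))K$. So for a large constant $K$ the
resulting measure $\nu$ qualifies. Its support has fewer than $3a$ points, which
gives (i). If $hx\in\Z$ and $x\notin\Z$, then $\hat\nu^0(x)=0$, so that
$|\hat\nu(x)|^2=O(a^{-4})$. Now \eqref{fejer} gives (ii).

The coefficient of a curve in $N$ is the infimum of the normalized multiplicities
of sections along it. Lemma \ref{orders}(ii) shows that this is at least $12/c-s$
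for $X_c$. For $C_v$ it is enough to see that Lemma \ref{orders}(iii) fails when
$m=1$ and $\varepsilon=0$. If $c>3a$, take $c'+c''=c$; the right side is then
$(\mu-c^2+c'c'')/c'c''<0$. At $2/p$ take the neighbours $1/(a+1)$ and $1/a$; the
inequality becomes
$$2-\frac5a\le2-\frac{5a+21}{a(a+1)}.$$
At $1/c$, for $c=a$ or $a+1$, take the neighbours $2/(2c\pm1)$; it becomes
$$18-\frac{10c}a\le4+\frac{4(\mu-c^2)}{4c^2-1}.$$
All three are false. The other fractions in $[1/(a+1),1/a]$ have $c>3a$.
\end{proof}

Put $v_0=pe_2+2e_1$. The next result says that the infimum along $C_{v_0}$ is not
attained, and so proves Theorem \ref{main3}.

\begin{proposition}\label{obstruction}
No non-zero Jacobi form $\phi$ of weight $sm$, index $n\le\mu m$ and order at least
$m>0$ has $\ord_{v_0}\phi\le(1+n_{v_0})m$.
\end{proposition}

\begin{proof}
Suppose that $\phi$ does. Since $\Theta$ is nef, the divisor of $\phi$ is
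$m(\sum C_v+N)+E$, where $E$ is effective, $E\equiv mP-(\mu m-n)\Theta$ and
$E\not\supset C_{v_0}$. Intersecting with $C_{v_0}$ gives $n=\mu m$. So $E$ has
degree zero on every component of $N$. It is therefore disjoint from the connected
component of $N$ that contains $C_{v_0}$. This includes the chain of curves $C_v$
over $[1/(a+1),1/a]$ and the five curves $X_c$ with $c=a,a+1,2a,p,2a+2$. For these
$c$, Lemmas \ref{orders}(ii) and \ref{zariski}(ii) give
$$m_c/m=12/c-s+O(a^{-4}).$$

Let $f(\tau)$ be the leading Taylor coefficient of $\phi$ along $z=2\tau/p$. It is
a power of $t=q^{1/p}$ times a power series in $t$ with non-zero constant term. We
compute the coefficient $\gamma$ of $t$ in $\frac1m\log f$ in two ways.

Put $y_1=q\zeta^{-a}$ and $y_2=q^{-1}\zeta^{a+1}$. The chain arises from the axes
in the $(y_1,y_2)$-plane by blowing up over the origin. The only horizontal
components of $N$ that meet it are the five above. So $\phi$ is a monomial times
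$$(1-y_1)^{m_a}(1+y_1)^{m_{2a}}(1-y_2)^{m_{a+1}}(1+y_2)^{m_{2a+2}}(y_1-y_2)^{m_p}\,u(y_1,y_2),$$
where $u$ defines $E$. On each axis $u$ is a polynomial with no zeros, so $u$ is a
non-zero constant modulo $y_1y_2$. Along $z=2\tau/p$ we have $y_1=y_2=t$. Hence
\begin{equation}\label{first}
-\gamma=\frac{m_a-m_{2a}+m_{a+1}-m_{2a+2}}m=\frac6a+\frac6{a+1}+O(a^{-4}).
\end{equation}

On the other hand, $f$ is a modular form on $X_p$ that vanishes only at cusps. At
the cusps with $x=d/p$ the $q$-order of $f^{1/m}$ exceeds that of
$\Delta_p^{1/p}$ by an amount $\varepsilon(d)=O(a^{-4})$, where $\varepsilon$ is an
even function on $\Z/p$. We solve
$$\varepsilon(d)=r_0+\tfrac12\sum_{j=1}^ar_jB_2(jd/p)$$
for $r_0,\dots,r_a$. Extend $j\mapsto r_j$ to an even function on $(\Z/p)^*$. The
Fourier coefficient of the right side at $h\ne0$ is
$(2\pi)^{-2}\sum_{l\ge1,\,p\nmid l}r_{h/l}/l^2$. Since $\sum_{l\ge2}l^{-2}<1$,
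there is a solution, and it has $r_j=O(a^{-4})$ for $j\ge1$. So $f^{1/m}$ has the
same order at every cusp as
$$\Delta_p^{1/p}\,\Delta^{r_0}\prod_j\big(\vartheta(\tau,jz)/\Delta^{1/24}\big)^{r_j},$$
where each $\vartheta$ is normalized as a modular form on $X_p$. The two are
therefore proportional. Along $z=2\tau/p$ the form $\Delta_p$ is
$\Delta(\tau/p)$, and the $j$th factor is a power of $t$ times
$\prod_{l\equiv\pm2j\ (p)}(1-t^l)$. So
$$-\gamma=24/p+r_a=24/p+O(a^{-4}).$$
This contradicts \eqref{first}, because $6/a+6/(a+1)-24/p=24/(p^3-p)$.
\end{proof}

We also need some room on either side of $L$.

\begin{lemma}\label{room}
There is a $\Q$-divisor $N^+\ge N$, with the same support and the same coefficient
along $C_{v_0}$, such that $L-N^+$ is nef. There are ample classes
$L(s',\mu')-N'$ and $L(s'',\mu'')-N''$, close to $L-N^+$, with $s'<s<s''$ and
$\mu''<\mu<\mu'$. Here $N'$ and $N''$ are effective and supported on $N$, and their
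coefficients there are strictly smaller than those of $N^+$.
\end{lemma}

\begin{proof}
Let $N_0$ be the connected component of the support of $N$ that contains
$C_{v_0}$. Add to $N$ a small effective divisor, supported on the other connected
components, that has negative degree on each of their curves. The result is $N^+$,
and $L-N^+$ is nef and big, with degree zero only on the curves of $N_0$.

Let $H$ be $\Theta$ or $M$. It is nef, and positive on some curve of $N_0$. Since
$N_0$ is connected and negative definite, there is a divisor $E$ with positive
coefficients on all components of $N$ such that $H+E$ is positive on every curve of
$N_0$. Then $L-N^++\delta(H+E)$ is ample for small $\delta>0$. It stays ample when
a very small multiple of the other one of $\Theta$ and $M$ is subtracted.
\end{proof}

\section{Potentials}\label{potentials}

From now on $p$ denotes an arbitrary prime. Constants called $C$ may depend on
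$a$, but never on $g$.

Let $\Lambda=\Z^{2g}$, with symplectic basis $e_j,f_j$. Vectors of $\Lambda$ are
taken to be primitive, and orthogonality refers to the symplectic form. A point
$Z=X+iY$ of $\HH_g$ embeds $\Lambda$ in $\C^g$, which carries the Hermitian form
$Y^{-1}$. Let $\ell_v=\ell_v(Z)$ be the squared length of $v$, so that
$\langle v,v'\rangle^2\le\ell_v\ell_{v'}$. For $v\in\langle e_1,\dots,e_g\rangle$
the \emph{flow} of $v$ is $Z\mapsto Z+\zeta v^2$. For other $v$ it is defined by
conjugating with $Sp_{2g}(\Z)$, and is written in the same way. It adds $\Im\zeta$
to $1/\ell_v$, and the flows of orthogonal vectors commute.

A \emph{potential of weight $k$} is a function $u$ on $\HH_g$, bounded above, such
that $u-k\log\det Y$ is psh. This notion is invariant under $Sp_{2g}(\R)$. It is
also preserved by pulling back along the map that takes a principal block of $Z$,
since a Schur complement of $Y$ is concave in $Y$. Say that $u$ has \emph{order} at
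least $t$ at $v$ if
$$\limsup_{y\to\infty}u(Z+iyv^2)/y\le-4\pi t\quad\text{for all }Z.$$
For example, if $F$ is a cusp form of weight $k$ and order $m$, then
$\log\|F\|^2=\log(|F|^2\det Y^k)$ has weight $k$ and order $m$ at every $v$. The
Phragm\'en--Lindel\"of principle, applied along the flow of $v$, turns the order
condition into the uniform bound
\begin{equation}\label{PL}
u\le\sup u-k\log\ell_v-4\pi t(1/\ell_v-1)\qquad\text{where }\ell_v\le1.
\end{equation}
So weights and lower bounds for orders pass to the supremum of a family that is
uniformly bounded above. We always take the upper semi-continuous regularization
of such a supremum.

\begin{lemma}\label{attenuation}
Let $u$ be a potential of weight $k$, and let $c>0$ and a small $r_0>0$ be given.
There is a potential $u_c$ of weight $k+c$, whose orders are at least those of
$u$, such that
$$u_c(Z)\ge\inf_{r\le r_0}\Big(\sup_{B(Z,r)}u-c\log r\Big)-O(1),$$
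where $B(Z,r)$ is a ball in the invariant metric.
\end{lemma}

\begin{proof}
Identify $\HH_g$ with the symmetric matrices $W$ of operator norm less than $1$.
Put $\delta(W)=\det(1-W\bar W)$, $\varphi=u-k\log\delta$ and $d(W)=1-\|W\|$. By
Kiselman's minimum principle \cite{Ki1},
$$\varphi_c(W)=\inf_{r<d(W)}\Big(\sup_{\|W'-W\|<r}\varphi(W')-c\log r\Big)$$
is psh. Take $r=\eps d(W)$ and use $\delta\le2d$. This shows that
$\varphi_c+(k+c)\log\delta$ is at most $O_\eps(1)$ plus the supremum of $u$ on an
invariant ball of radius $O(\eps)$. By \eqref{PL} it is a potential with the
required orders. It satisfies the lower bound at $W=0$. Let $u_c$ be the supremum
over all the identifications.
\end{proof}

Now write
$$Z=\begin{pmatrix}\sigma&z&w^t\\ z&\tau&x^t\\ w&x&\beta\end{pmatrix},\qquad
\beta\in\HH_{g-2},\quad w,x\in\C^{g-2},$$
and put $\Lambda_0=\langle e_1,e_2,f_2\rangle$. The group $G_1$ acts on $\HH_g$. It
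commutes with the pointwise stabilizer $G_2\subset Sp_{2g}(\R)$ of $\Lambda_0$,
which is the Jacobi group of the space $\sB$ of pairs $\xi=(\beta,w)$. Put
$$\kappa_1=4\pi(\Im z)^2/\Im\tau,\qquad\kappa_2=4\pi(\Im\beta)^{-1}[\Im w].$$
Then $\omega_\sB=dd^c(\kappa_2-\log\det\Im\beta)$ is an invariant K\"ahler form on
$\sB$. The co-ordinates $q_*$ of Section \ref{surface}, applied to the upper left
block, define a partial compactification of $\Gamma_1\backslash\HH_g$ on which $G_2$
acts. In it the locus $q_b=x=0$ is $S\times\sB$. Put $D_v=\{q_v=0\}$.

Let $u$ have weight $k$ and order at least $t$ at a marked vector $v$, and be
invariant under a subgroup of finite index in $\Gamma_1$. By \eqref{PL} the function
$u-k\log\det Y-t\log|q_v|^2$ extends to a psh function across $D_v$, on a finite
cover. Say that $u$ has \emph{type} $(t,n)$ at $v$ if its restriction to $D_v$ has
generic Lelong number at most $n$ along $C_v\times\sB$. That is, the supremum of
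the restriction over $|q_b|,|x|\le r$ is at least $(n+o(1))\log r^2$. Weights,
orders and types are additive.

\begin{lemma}\label{contact}
Suppose also that $k=1$ and $u\le0$. If there is a point $Z_0$ with $x=0$,
$u(Z_0)=0$ and $\ell_v(Z_0)=4\pi t$, then $u$ has type $(t,\ell_b(Z_0)/4\pi)$ at $v$.
\end{lemma}

\begin{proof}
Take the supremum of $u-\log\det Y$ at $Z_0+\zeta v^2+\zeta'b^2$ over the real
parts of $\zeta$ and $\zeta'$. This is a convex function of $(\Im\zeta,\Im\zeta')$
that touches $-\log\det Y$ from below at the origin. So it is at least
$-\ell_v(Z_0)\Im\zeta-\ell_b(Z_0)\Im\zeta'-O(1)$.
\end{proof}

The next two sections prove the following result.

\begin{theorem}\label{relative}
For $\eps>0$ and $g\ge g_0(\eps)$ there are $k,t\in(0,\eps]$ and a
$\Gamma_1$-invariant potential $u$ of weight $k$ with these properties. It has
order at least $1$ at every $v\notin\Lambda_0$, order at least $t$ at every
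$v\in\Lambda_0$, and type $(t,\eps)$ at every marked $v$.
\end{theorem}

\section{Cusps in a sparse congruence class}\label{sparse}

\begin{proposition}\label{cut}
Let $(\Lambda_1,V)$ be either $(\Lambda_0,b^\perp)$ or
$(\langle e_2,f_2\rangle,\langle e_2,f_2\rangle)$. Fix $T,A\ge1$ and $t_0>0$. For
$v\in\Lambda_1$ fix numbers $t_v\in[t_0,1/4]$, invariant under $\Gamma_1$ in the
first case and under $SL_2(\Z)$ in the second. For every prime $p\ge p_0(T,A,t_0)$
and every $g$ there is an invariant potential $U\le0$ of weight $1$ such that:

\noindent{\rm(i)} $U$ has order at least $t_v/4\pi$ at $v\in\Lambda_1$, and at least
$T/4\pi$ at every $v\in\Lambda_1+p\Lambda$ that is not in $V$. In the first case it
also has order at least $T/4\pi$ at every $v\ne\pm b$ in $\Z b+p\Lambda$.

\noindent{\rm(ii)} $U(iY)=0$ if $A^{-1}\le Y\le A$ and $\ell_v(iY)\ge t_v$ for all
$v\in\Lambda_1$.
\end{proposition}

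\begin{proof}
Put $\nu=2T$, $K_0=4\nu+2$ and $K=K_0(1+\nu)$. Choose in turn
$B,c_1,c_2,R_1,R,1/\delta,p$, each large compared with the data and with the earlier
choices. None depends on $g$.

Call $v$ \emph{sparse} if $v\in\Lambda_1+p\Lambda$. In the first case call $v$
\emph{central} if $v\in\Z b+p\Lambda$ and $v\ne\pm b$. The pairing of a central vector
with a sparse one is divisible by $p$. Extend the function $t_v$ as follows. It is
$R$ on central vectors, $T$ on the other sparse vectors outside $V$, $t_0$ on the
remaining sparse vectors outside $\Lambda_1$, and $\delta$ on vectors that are not
sparse. Call $Z$ \emph{thick} if $\ell_v\ge t_v/K$ for all $v$, and call $v$
\emph{short} at $Z$ if $\ell_v\le Kt_v$.

\smallskip\noindent\emph{Step 1. At a thick point, if some sparse $v\notin V$ has
$\ell_v\le R_1$, then the sparse vectors with $\ell\le R_1$ span a lattice of rank at
most $2$, whose saturation is sparse.}

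Take at most four such vectors that are linearly independent. If they were
dependent modulo $p$, then by Minkowski's theorem their saturation would contain a
vector with $\ell\le CR_1p^{-1/2}<\delta/K$. So they are independent modulo $p$.
Hence their saturation is sparse and has rank at most that of $\Lambda_1$. If the
rank is $3$, then the radical of the saturation is generated by a vector
$b'\in\Z b+p\Lambda$ with $\ell_{b'}\le CR_1^3<R/K$. Thickness forces $b'=\pm b$, and
then the lattice lies in $V$.

\smallskip\noindent\emph{Step 2. A function on the thick part.}

Call a primitive sublattice $\Pi\subset\Lambda_1+p\Lambda$ \emph{admissible} if
$\Pi\not\subset V$ and either $\Pi$ has rank $1$, or $\Pi$ has rank $2$ and
$|\operatorname{Pf}\Pi|\le e^{c_1}$. Let $|\Pi|^2$ be the Hermitian Gram determinant
of a basis. Then $\log|\Pi|^2$ is psh, since $|\Pi|$ is the norm of a holomorphic
section of a semi-negative bundle. In rank $2$, $|\Pi|^2$ is the Euclidean Gram
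determinant minus $(\operatorname{Pf}\Pi)^2$. Let $\HH^\circ$ be the complement of
the locally finite union of the analytic sets $|\Pi|=0$, for $\Pi$ admissible. Let
$h_j$ be the minimum of $\log|\Pi|^2$ over the admissible $\Pi$ of rank $j$, and put
$$\Psi=\nu\min\Big\{\sum_{j=1}^2\Big(\lambda_j(h_j-c_j)+\frac B2\lambda_j^2\Big):
\lambda_j\ge0,\ \lambda_1+\lambda_2\le1\Big\}\le0.$$
The minimum is a concave $C^{1,1}$ function of $(h_1,h_2)$. Its gradient is the
minimizer $\lambda$, and its Hessian has norm at most $1/B$. Say that $j$ is
\emph{active} at $Z$ if $\lambda_j>0$ at points arbitrarily near $Z$. Then
$h_j\le c_j$ and $h_j-c_j\le h_{j'}-c_{j'}+B$, where $j'$ is the other index.

Let $Z$ be thick and $j$ active. We claim that $h_j$ is attained by a unique lattice
$\Pi_j$, that $\Pi_j$ has a basis with $\ell\le R_1$, and that it contains every sparse
vector with $\ell\le e^{c_1}$. For $j=2$ a reduced basis has $\ell\le R_1$, by
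thickness, and Step 1 applies. For $j=1$ a second such vector would give an
admissible plane and so $h_2\le h_1+c_1$. This contradicts $h_1-c_1\le h_2-c_2+B$.

It follows that \emph{every short vector lies in $\Pi_j$ or is orthogonal to it.}
This is the claim if the vector is sparse and not central. Otherwise its pairings with
the basis of $\Pi_j$ are either less than $1$, or divisible by $p$ and less than $p$.

Put $\omega=-dd^c\log\det Y$. The $\omega$-gradient of $h_1$ is bounded by an
absolute constant. Where $\lambda_2<1$ we have
$h_2\ge c_2-c_1-B+\log(t_0/K)\ge2c_1$, so the same bound holds there for $h_2$.
Hence $dd^c\Psi\ge-C(\nu/B)\omega\ge-\omega/2$. So $f=\Psi-\log\det Y$ is strictly psh
on the thick part of $\HH^\circ$.

There define a quadratic form on $\Lambda_\R$ by
$$Q[v]=\ell_v+\nu\sum\lambda_j|P_jv|^2,$$
where $P_j$ is the orthogonal projection of $\C^g$ onto the complex span of $\Pi_j$.
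On $\R^g=\langle e_1,\dots,e_g\rangle_\R$ we have
\begin{equation}\label{Q}
Y^{-1}\le Q\le(1+\nu)Y^{-1},\qquad\tr(QY)\le g+2\nu.
\end{equation}
Let $v$ be short, and use co-ordinates in which $v\in\R^g$. Its flow fixes the vector
$\wedge^j\Pi_j\in\wedge^j\C^g$. So $f$ is invariant under the real flow of $v$, and
\begin{equation}\label{moment}
\frac d{dy}f(Z+iyv^2)=-Q[v].
\end{equation}

\smallskip\noindent\emph{Step 3. Presentations.}

Call a thick point $Z'\in\HH^\circ$ \emph{good} if $Q[v]\ge t_v$ for all $v$, and
call $v$ \emph{tight} there if $Q[v]=t_v$. At a good point $\ell_v\ge t_v/(1+\nu)$. A
\emph{presentation} of $Z\in\HH^\circ$ is an expression
$$Z=Z'+i\sum c_vv^2,\qquad c_v\ge0,$$
where $Z'$ is good and the sum is over vectors that are tight at $Z'$.

A tight vector has $\ell_v\le t_v$. If it is sparse and not central, then
$\ell_v\le1/2$. Indeed, if $v\notin V$, then $h_1\le c_1-B$, so
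$\lambda_1+\lambda_2=1$ and $\ell_v=T/(1+\nu)$. These bounds force all pairings
between tight vectors to vanish, so the expression makes sense. They persist at $Z$.
So the vectors in any two presentations of $Z$ are also mutually orthogonal, and we
can take co-ordinates in which they all lie in $\R^g$.

We show that $Z'$ is unique. Let $(Z',c')$ and $(Z'',c'')$ be two presentations, with
forms $Q'$ and $Q''$. Then
\begin{equation}\label{monotone}
\tr\big((Q'-Q'')(Y'-Y'')\big)=\sum(c''_v-c'_v)(Q'[v]-Q''[v])\ge0.
\end{equation}
With \eqref{Q} this gives $\tr(Y'^{-1}Y''+Y''^{-1}Y')\le2g+4\nu$. So the eigenvalues of
$Y'^{-1}Y''$ lie in $[1/K_0,K_0]$. Therefore the segment from $Z'$ to $Z''$ is thick,
and the vectors of both presentations are short along it. It lies in $\HH^\circ$,
because their flows would carry a zero of $|\Pi|$ to $Z$. By Step 2, $f$ is strictly
convex along the segment, with derivative given by \eqref{moment}. This contradicts
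\eqref{monotone} unless $Z'=Z''$.

Next we show that every $Z\in\HH^\circ$ has a presentation. The points in (ii) are good
and have $\Psi=0$, so some points do. The set of such $Z$ is closed in $\HH^\circ$.
Indeed, near a given $Z$ only finitely many $v$ can occur, and the bounds $Y'\le Y$ and
$\ell_v(Z')\le R$ keep $Z'$ in a compact set. A limit of such $Z'$ lies in $\HH^\circ$,
as before, and is good.

The set is also open. Let $Z_0$ have a presentation with good point $Z_0'$. For $Z$ near
$Z_0$ minimize
\begin{equation}\label{inf}
f\Big(Z-i\sum c_vv^2\Big)-\sum c_vt_v
\end{equation}
over $c_v\ge0$, where $v$ runs over the vectors tight at $Z'_0$ and $Z-i\sum c_vv^2$
stays in a small ball about $Z_0'$. By strict convexity the minimum is attained near
$Z'_0$. By \eqref{moment} the conditions for a minimum say that it gives a presentation.
Since $\HH^\circ$ is connected, presentations always exist.

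\smallskip\noindent\emph{Step 4. The potential.}

Define
$$U(Z)=\Psi(Z')+\log\det(Y'^{-1}Y)-\sum c_vt_v .$$
Locally $U-\log\det Y$ is the minimum of \eqref{inf}, so it is psh by Kiselman's minimum
principle. Since $\log\det(Y'^{-1}Y)\le\sum c_v\ell_v(Z')\le\sum c_vt_v$, we have
$U\le0$. So $U$ extends to a potential of weight $1$ on $\HH_g$. It is invariant and
satisfies (ii).

If $\ell_v(Z)<1/R$, then $v$ is orthogonal to the vectors of the presentation, and we can
assume that $v\in\R^g$. By \eqref{Q},
$$\sum c_{v'}t_{v'}=\tr(Q'(Y-Y'))\ge\tr(Q'Y)-g-2\nu,$$
and $\log\det(Y'^{-1}Y)\le\eps\tr(Q'Y)+O_\eps(1)$. Since $Y\ge v^2/\ell_v$, we get
$U\le O_\eps(1)-(1-\eps)t_v/\ell_v$. This proves (i).
\end{proof}

\begin{corollary}\label{up}
For $T\ge1$ and every prime $p\ge p_0(T)$ there is, for every $g$, a $\Gamma_1$-invariant
potential $u_p$ of weight $2$ with these properties. It has order at least $T/4\pi$ on
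$(\Lambda_0+p\Lambda)\setminus\Lambda_0$, order at least $1/16\pi$ on $\Lambda_0$, and type
$(1/16\pi,C)$ at every marked vector. Here $C$ is independent of $T$ and $p$.
\end{corollary}

\begin{proof}
Put $t'=1/288a^2$. For $v\in\Lambda_0$ let $c$ be the divisibility of its image in
$\Lambda_0/\Z b$, with $c=0$ for $v=\pm b$. Let $U'$ be given by the first case of
Proposition \ref{cut}, with $t_v=1/4-c^2t'$ for $c\le6a$ and $t_v=1/4$ otherwise. Apply
the second case to the lattice $b^\perp/\Z b$, with all $t_v=t'$, and let $U''$ be the
pull-back of the result to $\HH_g$. It has order at least $c^2t'/4\pi$ at
$v\in\Lambda_0$. Put $u_p=U'+U''$.

A vector of $(\Lambda_0+p\Lambda)\setminus\Lambda_0$ that is central or outside $b^\perp$ is
covered by $U'$. Any other is a multiple, in $b^\perp/\Z b$, of a sparse vector outside
$\langle e_2,f_2\rangle$, and is covered by $U''$.

For the type at a marked $v$ we use Lemma \ref{contact} and Proposition \ref{cut}(ii). For
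$U'$ take $Z_0=i\diag(Y_2,1)$, where $Y_2^{-1}[\alpha v+\alpha'v']=t_v\alpha^2+\alpha'^2/4$
and $v'$ is the next marked vector. For $U''$ take $Z_0$ with $w=x=0$, $\beta=i$,
$\tau=i/t'$, $z=d\tau/c$ and $\ell_b=1$.
\end{proof}

\section{Hecke translates of a form of small slope}\label{hecke}

\begin{proposition}\label{tai}
Let $\sP$ be a finite set of primes and $g\ge g_0(\sP)$. There is a potential of weight at
most $C$, invariant under a subgroup of finite index in $\Gamma_1$, that has type $(1,C)$ at
every marked vector. Its order at any $v$ is at least
$$\prod_{p\in\sP,\ v\notin\Lambda_0+p\Lambda}\Big(1+\frac1{2p}\Big).$$
The constant $C$ is independent of $\sP$.
\end{proposition}

\begin{proof}
By \eqref{slope} there is a cusp form $F$ of weight $k$ and order exactly $m\ge gk/C$. Choose
a multiple $J$ of $\prod_{p\in\sP}p$ with $g\le J^2\le4g$. The vectors
$$y_1=f_1,\qquad y_2=f_2+e_3,\qquad y_3=e_2+f_3$$
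are mutually orthogonal. Pairing with them defines a map $\chi:\Lambda\to\Z^3$ that is
bijective on $\Lambda_0$ and surjective on $\Lambda_0^\perp$. The lattice
$$\Lambda'=\chi^{-1}(J\Z^3)+\sum\Z y_i/J$$
is unimodular and meets $\Lambda_0\otimes\Q$ in $J\Lambda_0$. Regard $F$ as a modular form
for $Sp(\Lambda')$ and put $u_F=(J^2/m)\log\|F\|^2$. This has weight $J^2k/m\le C$. If $d$
divides $J$ and $\chi(v)$, then $(J/d)v\in\Lambda'$, so $u_F$ has order at least $d^2$ at $v$.

Average $u_F$ over the finite group $G_2(\Z/J^2)$. If $v\notin\Lambda_0+p\Lambda$, then its
orbit modulo $p$ is $(v+\Lambda_0^\perp)\setminus\Lambda_0$. On this set $\chi$ vanishes with
probability at least $\frac34p^{-3}$, and different primes are independent. Since
$1+\frac34(p^2-1)p^{-3}\ge1+1/2p$, the average has the stated orders. The group $G_2(\Z)$
preserves $D_v$ and $C_v\times\sB$, so it remains to find the type of $u_F$.

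Expand $F=\sum\phi_Te^{2\pi i\tr(TZ_2)}$, where $Z_2$ is the upper left block. The set of $T$
that occur is invariant under $GL(I)$, where $I=J\langle e_1,e_2\rangle$ is a primitive
isotropic plane in $\Lambda'$. Write the $T$ as matrices in a basis of $I$. Among those with
$T_{11}=m$, let $n_0$ be the least value of $T_{22}-T_{12}^2/m$. Restrict the first
Fourier--Jacobi coefficient of $F$ to a torsion section on which it is non-zero, and take the
norm down to level one. This gives a form in genus $g-1$ of slope at most $k/n_0$. So
$n_0\le Cgk\le Cm$, by \eqref{slope}. We can assume that $|T_{12}|\le m/2$. Hence for each
marked $v$ there is a $T$ with
$$\phi_T\ne0,\qquad T[Jv]=m,\qquad T[Je_1],\,T[Je_2]\le Cm.$$

Let $j$ be the multiplicity of $\phi_T$ along $x=0$. In co-ordinates adapted to $\Lambda'$,
$\phi_T$ is a Jacobi form in a period matrix of an abelian variety $A$ of dimension $h=g-2$
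and two points $z_1,z_2\in A$. The vector $Jf_2$ is primitive in $\Lambda'/I$ and pairs with
$Je_1$ and $Je_2$ to give $0$ and $\pm J^2$. So $x=0$ says that $z_2$ is a certain point of
exact order $n=J^2$. By monodromy, $\phi_T$ has multiplicity $j$ along all the sections of
exact order $n$, and there are at least $n^{2h}/2$ of them.

For general $A$ and $z_1$, the divisor of $\phi_T$ in $z_2$ is $2T[Je_2]$ times the
polarization. Push it forward under multiplication by $n$. The result is $2T[Je_2]n^{2h-2}$
times the polarization and has multiplicity at least $jn^{2h}/2$ at the origin. A divisor in
$d$ times a principal polarization has multiplicity at most $dh$ at every point (Koll\'ar;
Ein and Lazarsfeld \cite{EL}). So $j\le Cgm/J^4$.

Thus the leading coefficient of $F$ along $D_v$ contains a term $q_b^{T[b]}\phi_T$, of degree at
most $Cm/J^2+Cgm/J^4$ in $(q_b,x)$. Multiplying by $J^2/m$ gives type $(1,C)$.
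\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Choose $T$ large. Then choose a finite set $\sP$ of primes $p\ge p_0(T)$ for which
$\Sigma=\sum_{p\in\sP}1/p$ is large. Let $u_\sP$ be given by Proposition \ref{tai}, and put
$$u=\frac{u_\sP}{1+\Sigma/4}+\frac{8\pi}{T\Sigma}\sum_{p\in\sP}\frac{u_p}p .$$
Let $v\notin\Lambda_0$. If the primes with $v\in\Lambda_0+p\Lambda$ contribute at least half of
$\Sigma$, then the second term has order at least $1$ at $v$. Otherwise the first term does. The
weight, the order $t=1/(1+\Sigma/4)+1/2T$ on $\Lambda_0$ and the Lelong numbers are all
$O(1/T+1/\Sigma)$. Finally, replace $u$ by the maximum of its finitely many
$\Gamma_1$-translates.
\end{proof}

\section{$R_g(s)$ is not finitely generated}\label{patch}

Let $\eps$ be small in terms of $a$, and let $u,k,t$ be as in Theorem \ref{relative}. We write
$\lesssim$ for an inequality that holds up to an additive constant. The constant may depend on
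$g$ and on the other choices, but not on the point or the chart.

Cover $S$ by finitely many co-ordinate balls, each relatively compact in a larger one, on which
the curves $C_v$ and the components $X_c$ of $N$ are co-ordinate hyperplanes $q_v=0$ and $z_c=0$.
Add the co-ordinates $q_b$ and $x$, and co-ordinates on $\sB$ near $\xi_0=(i,0)$. Translating by
$G_2$ gives charts all along $S\times\sB$. We use Hilbert--Schmidt norms. Then the changes of
chart are bi-Lipschitz near $S\times\sB$, with constants independent of $g$. In each chart
$$\varphi=u-k\log\det Y-t\sum\log|q_v|^2$$
is psh, where the sum is over the $C_v$ in the chart. By \eqref{PL} and the maximum principle it
is bounded above, uniformly in the chart. We normalize $u$ so that $\varphi\le0$.

\begin{lemma}\label{psi}
There is a function $\psi\le0$ on $\sB$, not identically $-\infty$, with
$dd^c\psi\ge-C\eps\,\omega_\sB$ and the following property. For every point $(y,\xi)$ of
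$S\times\sB$ in a chart, and all small $r$,
$$\sup_{B((y,\xi),r)}\varphi\ \gtrsim\ \psi(\xi)+C\eps\log r .$$
For $y\in C_v$ the same holds for the restriction of $\varphi$ to $D_v$.
\end{lemma}

\begin{proof}
We treat $S$. The same argument applies to each $C_v$ inside $D_v$, and the resulting functions
$\psi$ are then added. The generic Lelong number of $\varphi$ along $S\times\sB$ is at most that
of $\varphi|_{D_v}$ along $C_v\times\sB$. So, with $c=3\eps$ and $r_0$ small,
$$\hat\varphi(y,\xi)=\inf_{r\le r_0}\Big(\sup_{B((y,\xi),r)}\varphi-c\log r\Big)$$
is psh and not identically $-\infty$. Add to it $k\log\det\Im\beta$ and the local weight of a
smooth metric on $kM-t\sum C_v$ over $S$. The functions so obtained from two charts differ by at
most $C\eps$. To see this, replace $r$ by $r/C$ in the infimum; the variation of the automorphy
factor on the ball is negligible when $r_0$ is small.

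Now subtract in each chart $C'\eps$ times the squared distance from its centre, with $C'$ large,
and take the supremum over all charts. Each term loses to another near the edge of its chart. So
we get a function $\hat u$ on $S\times\sB$, bounded above, with
\begin{equation}\label{uhat}
dd^c\hat u\ge-C\eps(\omega_S+\omega_\sB),\qquad
\hat u\lesssim\sup_{B(\cdot,r)}\varphi-c\log r,
\end{equation}
where $\omega_S$ is a K\"ahler form on $S$.

Pull back to a smooth projective surface $S'$ that is finite over $S$. Fix a sufficiently ample
line bundle $A$ on $S'$, with a smooth positive metric, such that $K_{S'}+A$ is globally generated.
Put $\lambda=1/C''\eps$, with $C''$ large. By Skoda's theorem $e^{-\lambda\hat u}$ is integrable on
every fibre $S'\times\{\xi\}$ on which $\hat u\not\equiv-\infty$. Let $\Gamma(\xi)$ be the Gram
matrix of a basis of $H^0(K_{S'}+A)$ for the weight $e^{-\lambda\hat u}$. The direct image of an
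adjoint bundle with a psh weight is positively curved \cite{Be,PT}, and so is its determinant. The
size of $\Gamma$ is independent of $g$. So $\psi=-\lambda^{-1}\log\det\Gamma$ satisfies
$dd^c\psi\ge-C\eps\,\omega_\sB$.

The eigenvalues of $\Gamma$ are bounded below, and its trace is comparable to
$\int e^{-\lambda\hat u}$. So $\psi$ is bounded above and
$\log\int e^{-\lambda\hat u}\lesssim-\lambda\psi$. Hence every ball of radius $r$ in $S$ contains a
point where $\hat u\gtrsim\psi+(4/\lambda)\log r$. Combine this with \eqref{uhat}.
\end{proof}

A \emph{position} of a point $Z\in\HH_g$ is a chart in which $Z$ has co-ordinate $\xi=\xi_0$ and in
which
$$\rho=|q_b|+|x|$$
is small. Let $\psi_\rho$ be the supremum of $\psi$ on the ball of radius $\sqrt\rho$ about the point
of $\sB$ that corresponds to $\xi_0$. Call the position \emph{clean} if
$\psi_\rho\ge\sqrt\eps\log\rho$. Let $n_v^+,n_c^+$ be the coefficients of $N^+$, and put
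\begin{align*}
\sL&=\mu\log|q_b|^2+\sum(1+n^+_v)\log|q_v|^2+\sum n^+_c\log(|z_c|^2+|x|^2),\\
\theta&=\log|q_b|^2+\sum_{n_v^+>0}\log|q_v|^2 .
\end{align*}
Different positions of $Z$ give the same $\sL$ and $\log\rho$, up to a bounded amount. By Lemma
\ref{zariski}(iii), no two adjacent curves $C_v$ both have $n_v^+=0$.

\begin{lemma}\label{aux}
There are $C_1,\delta>0$, depending only on $a$, and a potential $U'$ of weight $s'$ and order at
least $1$ on $\Lambda_0$, such that $U'\gtrsim\sL+C_1\log\rho-\delta\theta$ in every position.
\end{lemma}

\begin{proof}
Let $\mathbf x$ be the matrix with columns $w$ and $x$. Put
$$Z_2'=Z_2-\mathbf x^t(\beta+i)^{-1}\mathbf x,\qquad x'=(\beta+i)^{-1}x .$$
The map $Z\mapsto Z_2'\in\HH_2$ is obtained by adding $i$ to $\beta$, applying the symplectic
inversion in that block and taking the upper left block. It is $Sp_4(\R)$-equivariant, and
$\log\det\Im Z_2'-\log\det Y$ is psh. Evaluating $\Im(Z+\diag(0,i))$ on the vector $(0,1,-x')$ shows
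that $|x'|^2\le\Im\tau'$. So if $\phi$ has weight $(s'+j)m$, index $n\ge m$ and order at least $m$,
then
$$\frac1m\log|\phi(\tau',z')e^{2\pi in\sigma'}|^2+j\log|x'|^2+s'\log\det\Im Z_2'$$
is a potential of weight $s'$ and order at least $1$ on $\Lambda_0$.

Let $\phi$ run over bases of sections of a large multiple of each of the ample classes
\begin{gather*}
L(s',\mu')-N',\qquad L(s',\mu')-N'+n'_c(M+X_c),\\
L(s'',\mu'')-N''+\sum n''_c(M+X_c)
\end{gather*}
from Lemma \ref{room}. Lemma \ref{orders}(i) gives the order condition. Let $U'$ be the supremum of
the translates of these potentials under $\Gamma_1\times G_2$. In a position $Z_2'=Z_2+O(|x|^2)$. So
the first two kinds of class give
$$U'\gtrsim\mu'\log|q_b|^2+\sum(1+n'_v)\log|q_v|^2+\sum n'_c\log(|z_c|^2+|x|^2),$$
which is enough when $|q_b|\ge|x|$. The third gives
$$U'\gtrsim\mu''\log|q_b|^2+\sum(1+n''_v)\log|q_v|^2+C\log|x|,$$
which is enough when $|x|\ge|q_b|$.
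\end{proof}

\begin{lemma}\label{global}
There is a potential $G$, of weight less than $s$ and order at least $1$ at every vector, such that
$G\gtrsim\sL+C_1\log\rho$ in every clean position.
\end{lemma}

\begin{proof}
Let $Z$ be in a clean position. Suppose first that the chart contains no $C_v$ with $n_v^+=0$, or
that $|q_v|\ge\rho$ for that curve. Let $m(r)$ be the supremum of $\varphi$ on the co-ordinate ball
of radius $r$ about $Z$. For $r_1=C\sqrt\rho$, Lemma \ref{psi} gives
$m(r_1)\ge C\sqrt\eps\log r_1$, since $\rho$ is small. The function $m$ is convex in $\log r$ and is
at most $0$. So
\begin{equation}\label{lelong}
m(r)\ge C\sqrt\eps\log r\qquad\text{for all }r\le r_1 .
\end{equation}
If instead $n_v^+=0$ and $|q_v|<\rho$, rescale the co-ordinate $q_v$ so that it has modulus $\rho$ at
$Z$. The function $\varphi$ is still at most $0$ on the unit chart, and its restriction to $D_v$ is
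unchanged. So \eqref{lelong} holds in the new co-ordinates, by the last part of Lemma \ref{psi}.

In either case the invariant ball $B(Z,r)$ contains a co-ordinate ball whose radius is a constant
times $r\rho e^{\theta/2}$. Since $\theta\lesssim\log\rho$, we get
$$\sup_{B(Z,r)}u\gtrsim t\sum\log|q_v|^2+C\sqrt\eps\,(\log r+\theta).$$
So for $c=C\sqrt\eps$ the potential of Lemma \ref{attenuation} satisfies
$u_c\gtrsim t\sum\log|q_v|^2+C\sqrt\eps\,\theta$. Put $G=(1-t)U'+u_c$. Since $\eps$ is small, its
weight is less than $s$ and $(1-t)\delta\ge C\sqrt\eps$. The bound follows from Lemma \ref{aux} and
$\sL\lesssim\sum\log|q_v|^2$.
\end{proof}

The potential $G$ is more singular along $S$ than we want, by a definite amount. The point of what
follows is that this can be corrected to within any $\eta>0$, while $g$ stays fixed. Choose $\xi_1$
with $\psi(\xi_1)>-\infty$, and a point $Z_1$ with $x=0$ and $\xi=\xi_1$. For $\lambda>0$ put
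$$Z_\lambda(y)=Z_1+iy(v_0^2+\lambda b^2).$$
We can assume that as $y\to\infty$ this tends to a point over $C_{v_0}$ that lies on no other
component of $N$. For large $y$ its positions are clean.

\begin{proposition}\label{extension}
For every $\lambda,\eta'>0$ there is a potential $U$ of weight $s$, with order at least $1$ at every
vector, such that
$$U(Z_\lambda(y))\ge-4\pi y(1+n_{v_0}+\lambda\mu+\eta')\qquad\text{for all large }y.$$
\end{proposition}

\begin{proof}
Let $\eta>0$ be small and rational. Let $\phi$ be a general section of a large multiple $m$ of the
ample class $L-N^++\eta(L(s',\mu')-N')$. It is a Jacobi form of weight $s_1m$ and index $\mu_1m$,
where $s_1=s+\eta s'$ and $\mu_1=\mu+\eta\mu'$. It vanishes along $m(N^++(1+\eta)\sum C_v)$. Put
$$F_1=\frac1m\log|\phi|^2+s_1\log\Im\tau-\mu_1\kappa_1,\qquad F_2=\frac{C_1}{\sqrt\eps}\,\psi .$$
Then $F_1(\tau,z)$ is $\Gamma_1$-invariant and bounded above, and
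$dd^cF_2\ge-C\sqrt\eps\,\omega_\sB$. Since $\eps$ is small,
$$H^1=F_1+F_2+\mu_1\kappa_1+\frac{\mu_1}2\kappa_2-4\pi(\mu_1+\eta)\Im\sigma
+s_1\log\frac{\det Y}{\Im\tau\,\det\Im\beta}$$
has the property that $H^1-s_1\log\det Y$ is psh. For $(\gamma,h)\in G_1\times G_2$ let
$H^{\gamma,h}$ be the same expression in the co-ordinates of $\gamma hZ$, with $F_1$ and $F_2$
transported by $\gamma$ and $h$. Put $H=\sup H^{\gamma,h}$. We claim that in every position, with
$\rho$ small in terms of $\eta$ and $g$,
\begin{equation}\label{upper}
H\lesssim\sL+C_1\max(\psi_\rho/\sqrt\eps,\ \log\rho),\qquad H\lesssim-4\pi\mu/\ell_b .
\end{equation}

Let $\pi_1(Z)=(\tau,z)$ and $\pi_2(Z)=(\beta,w)$; the map $\pi_j$ is $G_j$-equivariant. The block of
$Z$ that omits the first row and column is at distance $O(\rho)$ from $\HH_1\times\HH_{g-2}$, and so
is that of $\gamma hZ$. Hence at $\gamma hZ$ we have
$$4\pi\Im\sigma\ge4\pi/\ell_b+(1-O(\rho))(\kappa_1+\kappa_2),\qquad
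\det Y\le\Im\tau\,\det\Im\beta/\ell_b .$$
With $\kappa=(\kappa_1+\kappa_2)(\gamma hZ)$ this gives
\begin{equation}\label{terms}
H^{\gamma,h}(Z)\le F_1(\pi_1hZ)+F_2(\pi_2\gamma Z)-\frac{4\pi(\mu_1+\eta)}{\ell_b}
-s_1\log\ell_b-\frac\eta2\kappa .
\end{equation}
The second bound in \eqref{upper} follows.

For the first, use the Iwasawa decomposition of $h$. Its compact part changes $\tau$ by $O(|x|^2)$.
The rest changes $z$ by $l\cdot x$, where $l$ is the Heisenberg parameter, and makes
$\kappa_2=4\pi|l|^2$. The same applies to $\gamma$, with the two blocks exchanged. So $\pi_1hZ$ and
$\pi_2\gamma Z$ are displaced from $\pi_1Z$ and $\pi_2Z$ by $O(|x|(1+\sqrt\kappa))$.

The displacement multiplies each $|z_c|+|x|$ by $O(1+\sqrt\kappa)$, and changes each $\log|q_v|$ by
$O(1+\sqrt\kappa)$. So the divisor of $\phi$ gives
$$F_1(\pi_1hZ)-\frac{4\pi\mu_1}{\ell_b}\le\sL+\eta\sum\log|q_v|^2+s_1\log\Im\tau+O(1+\sqrt\kappa).$$
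This remains true if the displaced point leaves the chart. For then $|x|\sqrt\kappa$ is bounded below,
and we need only the order of $\phi$, which is Lipschitz. The terms in $\eta$ absorb $\log\Im\tau$,
$\log\ell_b$ and $\sqrt\kappa$. If $\kappa\le\rho^{-1/2}$, then $\pi_2\gamma Z$ is within $\sqrt\rho$ of
$\pi_2Z$, so $F_2\le C_1\psi_\rho/\sqrt\eps$. Otherwise $-\eta\kappa/4\lesssim C_1\log\rho$. This proves
\eqref{upper}.

Fix a very small $\rho_0$. Let $\sR$ be the open set of points that have a position with $\rho<\rho_0$
and $\psi_\rho>\sqrt\eps\log\rho$. A boundary point of $\sR$ has a clean position. It also has a position
in which either $\rho\ge\rho_0$ or $\psi_\rho\le\sqrt\eps\log\rho$. By Lemma \ref{global} and
\eqref{upper},
$$H\lesssim\sL+C_1\log\rho\lesssim G\qquad\text{on the boundary of }\sR .$$
So, for a large constant $A$, the function
$$U_1=\max(G,H-A)\ \text{ on }\sR,\qquad U_1=G\ \text{ elsewhere},$$
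is a potential of weight $s_1$.

It has order at least $1$ at $b$, by \eqref{upper}. Along the imaginary flow of any other vector,
$\ell_b$ is bounded below. Then $\rho$ is bounded below at the points that lie in $\sR$, so that
$H\lesssim\sL\lesssim G$ there. Thus $U_1$ has order at least $1$ at every vector.

On $x=0$ we can choose $\gamma$ and $h$ so that $\kappa=0$. This gives
$H\ge F_1+F_2-4\pi(\mu_1+\eta)/\ell_b-s_1\log\ell_b$. Hence
$$U_1(Z_\lambda(y))\ge-4\pi y(1+n_{v_0}+\lambda\mu+O(\eta))$$
for large $y$. Finally $G(Z_\lambda(y))\ge-O(y)$, and $G$ has weight less than $s$. Both facts are
independent of $\eta$. So we can take $U=(1-\alpha)U_1+\alpha G$ with $\alpha=O(\eta)$.
\end{proof}

What remains is to compare this with Proposition \ref{obstruction}.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $s$ as in Section \ref{surface}; it tends to $0$ as $a\to\infty$. Let $g$ be large, so that Theorem
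\ref{relative} applies and $sM-D$ is big. Suppose that $R_g(s)$ is finitely generated. Then for some $m$
the forms $F_1,\dots,F_r$ of weight $sm$ and order at least $m$ generate the $m$th Veronese subring.

We claim that every potential $U$ of weight $s$ and order at least $1$ everywhere satisfies
\begin{equation}\label{minimal}
U\lesssim\frac1m\log\sum\|F_i\|^2 .
\end{equation}
By \eqref{PL}, the supremum of the $Sp_{2g}(\Z)$-translates of $U$ defines a psh metric on $sM-D$ over the
locus of degenerations of torus rank at most $1$. The complement has codimension $2$, so by normality the
metric extends to $A_g^F$. Pass to a resolution on which the $F_i$ have a fixed divisor and no other base
points. The fixed divisor is $m$ times the negative part of the Zariski decomposition. Every closed positive
current in a big class contains the negative part \cite{Bo}; see also \cite[\S6]{BEGZ}. This gives
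\eqref{minimal}.

Restrict $F_i$ to $x=0$, $\xi=\xi_1$, and expand it as $\sum_n\phi_{i,n}(\tau,z)e^{2\pi in\sigma}$. Each
$\phi_{i,n}$ is a Jacobi form of weight $sm$, index $n$ and order at least $m$. Evaluate \eqref{minimal} along
$Z_\lambda(y)$, use Proposition \ref{extension} and let $\eta'\to0$. We get
$$\min_{i,n}\big(\ord_{v_0}\phi_{i,n}+\lambda n\big)\le m(1+n_{v_0}+\lambda\mu)\qquad\text{for all }\lambda>0 .$$
So the point $(m\mu,\,m(1+n_{v_0}))$ lies in the Newton polygon of the integer points
$(n,\ord_{v_0}\phi_{i,n})$. It therefore dominates a rational convex combination of two of them. The
corresponding product of powers of two forms $\phi_{i,n}$ contradicts Proposition \ref{obstruction}.
\end{proof}

\section{Other bases and higher level}\label{higher}

\begin{proof}[Proof of Corollary \ref{main2}]
If the total co-ordinate ring were of finite type over $\Z$, or over a field of characteristic zero, then by
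flat base change it would be so over $\C$. The same would then hold for its subring $R_g(s)$, which is cut out
by a ray in the grading.

Now take any toroidal compactification at level $n$, and let $D'$ be the sum of its boundary divisors of torus
rank one. By Koecher's principle the section ring of the Weil $\Q$-divisor $sM-nD'$ is the ring of forms of level
$n$ and slope $s$. Its invariants under $Sp_{2g}(\Z/n)$ are $R_g(s)$, so it is not finitely generated. On a Mori
dream space every section ring is.
\end{proof}

\begin{remark}
The value of $g_0$ given by this proof is enormous, because $\sum1/p$ must be large for a set of large primes
whose product is at most $2\sqrt g$. The question remains open for $7\le g<g_0$, and over fields of positive
characteristic. The rank of $\Lambda_0$ matters: for a sublattice of rank $j$ the gain at $p$ in Proposition
\ref{tai} would be about $p^{2-j}$, and these numbers have a finite sum when $j\ge4$.
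\end{remark}

\end{document}
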